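\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theoremM}{Theorem}
\newtheorem{corollaryM}[theoremM]{Corollary}
\newtheorem{definitionM}[theoremM]{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Lie}{\mathcal{L}}

\begin{document}
\title{Uniform limits of Poisson structures of small corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniform limit of Poisson structures satisfies the Jacobi identity at every point where it is differentiable and has corank at most three. This holds in all dimensions, and the bound on the corank is optimal. We also show that, at such a point, the Jacobiator of a $C^2$ bivector field is controlled by the square root of its $C^0$-distance to the set of Poisson structures. The exponent is optimal as well.
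\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central theme of $C^0$ symplectic geometry is that conditions involving derivatives may survive uniform limits. The prototype is the Eliashberg--Gromov theorem on limits of symplectomorphisms. For Poisson brackets of functions the phenomenon was discovered by Cardin and Viterbo \cite{CV08}, and was developed by Humili\`ere \cite{Hu09}, Entov and Polterovich \cite{EP10} and Buhovsky \cite{Bu10}, who found the sharp rate.

Part of this theory has been carried over to Poisson manifolds. Joksimovi\'c and M\u{a}rcu\c{t} proved that the Hofer norm is non-degenerate \cite{JM21}, Joksimovi\'c obtained the analogue of the Eliashberg--Gromov theorem \cite{Jo23}, and Cardona and Gironella studied Poisson homeomorphisms and coisotropic submanifolds \cite{CG26}. In all these works the Poisson structure is fixed. In this paper we let it vary, and we ask when the Jacobi identity itself, a non-linear first order equation, survives uniform limits. The difficulty is that the rank can drop in the limit, so that the symplectic leaves need not converge. We determine exactly for which coranks the identity always survives.

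To formulate the results, let $\Pi(M)$ denote the set of smooth Poisson structures on a manifold $M$. Any bivector field $\pi$ defines a bracket $\{f,g\}=\pi(\d f,\d g)$. At a point where $\pi$ is differentiable, it also has a \emph{Jacobiator}, which is the trivector
\[ \Jac_\pi(\d f,\d g,\d h):=\{f,\{g,h\}\}+\{g,\{h,f\}\}+\{h,\{f,g\}\}. \]
The \emph{corank} of $\pi$ at $p$ is $\dim M-\rk\pi_p$.

\begin{definitionM}
A continuous bivector field on $M$ is called a \textbf{Poisson limit} if it is the limit, uniformly on compact sets, of a sequence in $\Pi(M)$.
\end{definitionM}

No bound is imposed on the derivatives of the sequence. Our first main result is the following (see Theorem \ref{thm:rank:jump} for a more precise version).

\begin{theoremM}[Rigidity]
\label{thm:main:one}
If a Poisson limit $\pi$ is differentiable at $p$ and has corank at most $3$ at $p$, then $\Jac_\pi(p)=0$.
\end{theoremM}

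Let us spell out some special cases.
\begin{enumerate}[-]
\item In corank $0$ the theorem reduces to the elementary fact that a uniform limit of closed 2-forms is closed. In corank $1$ the rank cannot drop either. In coranks $2$ and $3$ it can, and the approximating structures may be singular.
\item A $C^1$ Poisson limit whose corank is everywhere at most $3$ is Poisson. A Lipschitz one satisfies the Jacobi identity almost everywhere.
\item The Jacobiator vanishes at the zeros of $\pi$. So for $\dim M\le 5$ no assumption on the corank is needed, while for $\dim M=6,7$ the Jacobi identity can fail only at points of rank $2$.
\end{enumerate}

Our second main result is a quantitative form of the first. Norms are taken over the unit ball $B\subset\R^n$.

\begin{theoremM}[Sharp stability]
\label{thm:main:two}
Let $\pi$ be a bivector field on $B$ with $\|\pi\|_{C^2}\le K$. Assume that $\pi(0)$ has corank at most $3$ and that its non-zero singular values are at least $1/K$. Then
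\[ |\Jac_\pi(0)|\le C\,\|\pi-\pi'\|_{C^0}^{1/2},\qquad \text{for all } \pi'\in\Pi(B), \]
where $C$ depends only on $n$ and $K$.
\end{theoremM}

If $\pi'$ were also bounded in $C^2$, this would follow by interpolation. The content of the theorem is that the Jacobi identity for $\pi'$ replaces all bounds on its derivatives. The exponent $1/2$ cannot be improved (Example \ref{ex:exponent}), and neither can the bound on the corank.

\begin{theoremM}[Optimality]
\label{thm:main:three}
For all $m\ge1$ and $c\ge 4$, the open cube of dimension $2m+c$ carries a smooth Poisson limit of constant corank $c$ whose Jacobiator vanishes nowhere. It is a limit of Poisson structures of constant rank $2m+4$.
\end{theoremM}

Theorem \ref{thm:main:one} also has a counterpart in Dirac geometry.

\begin{corollaryM}
\label{cor:Dirac}
Let $L\subset TM\oplus T^*M$ be a smooth Lagrangian subbundle which is a limit of Dirac structures, uniformly on compact sets. If $\dim(L\cap T^*M)\le3$ everywhere, then $L$ is a Dirac structure.
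\end{corollaryM}

Theorems \ref{thm:main:one} and \ref{thm:main:two} follow, by rescaling, from a single statement about perturbations of a constant bivector. Its proof goes as follows. A non-zero Jacobiator produces Hamiltonian isotopies which move all points much farther than the size of their Hamiltonians. We obtain them by conjugating flows, a device familiar from the rigidity of Poisson brackets \cite{CV08,Hu09}. This contradicts the energy-capacity inequality of Lalonde and McDuff \cite{LM95}, applied leafwise as in \cite{JM21}, provided that the leaves contain large enough symplectic balls. In general they do not, because their new directions may be arbitrarily thin. Our key observation is that, if there are only two new directions, then either the leaf carries a finite invariant measure in those directions, or its universal cover, taken after removing a suitable closed set, does contain large balls. The use of coverings to bound the displacement energy is known from Hofer geometry (see, e.g., \cite{LP97}).

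The example behind Theorem \ref{thm:main:three} is a coupling, in the sense of \cite{Vo01}, associated with a contact fiber bundle \cite{Le04}. Its existence rests on Eliashberg's classification of overtwisted contact structures \cite{El89}. The example is local, and we do not address what happens in corank at least $4$ on closed manifolds.

\medskip
\noindent\textbf{Organization of the paper}. In Section \ref{sec:linearized} we state the result about perturbations of a constant bivector and deduce Theorems \ref{thm:main:one} and \ref{thm:main:two}. Section \ref{sec:flows} contains two constructions with Hamiltonian flows, and Section \ref{sec:leaves} studies two-dimensional leaves. These are combined in Section \ref{sec:proof}. Section \ref{sec:example}, which can be read on its own, proves Theorem \ref{thm:main:three}. Corollary \ref{cor:Dirac} is proved in the Appendix.

\section{The linearized Jacobi identity}
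\label{sec:linearized}

We write points of $\R^n=\R^{2m}\times\R^d$ as $z=(x,y)$, and we set
\[ \pi_0:=\sum_{i=1}^m\partial_{x_{2i-1}}\wedge\partial_{x_{2i}},\qquad Q(a,R):=\{|x_i|<a,\ |y|<R\}. \]
The bracket of $\pi_0$ is denoted by $\{\cdot,\cdot\}_0$. Given a bivector field $\ell$ with linear coefficients, let $J_\ell$ be the Jacobiator of $\pi_0+\ell$ at the origin. On linear functions it is given by
\begin{equation}\label{eq:J}
J_\ell(f,g,h)=\{f,\ell(\d g,\d h)\}_0+\{g,\ell(\d h,\d f)\}_0+\{h,\ell(\d f,\d g)\}_0 .
\end{equation}
The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$, and are uniform in $z$. The following result is proved in Section \ref{sec:proof}.

\begin{theorem}
\label{thm:linearized}
Let $\eps_k>0$ and $0<R_k\le1$ satisfy $\eps_k/R_k\to0$. Let $\pi_k$ be Poisson structures on $Q(1,R_k)$, of rank at most $2m+2$, such that
\begin{equation}\label{eq:hypothesis}
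\pi_k=\pi_0+\eps_k\ell+o(\eps_k),
\end{equation}
where $\ell$ has linear coefficients. Then $J_\ell=0$.
\end{theorem}

In the rest of this section we derive our rigidity results from it. We regard bivector fields on $\R^n$ as matrix-valued functions. Note that if $\pi$ is Poisson, then so is $z\mapsto\pi(rz)$, for any $r>0$.

\subsection{Rigidity}

Ranks are even, so in corank at most $3$ the rank hypothesis of the next result is automatic. Hence it implies Theorem \ref{thm:main:one}.

\begin{theorem}
\label{thm:rank:jump}
Let $\pi_k\in\Pi(M)$ converge to $\pi$ uniformly on a neighborhood of $p$, on which $\rk\pi_k\le\rk\pi_p+2$. If $\pi$ is differentiable at $p$, then $\Jac_\pi(p)=0$.
\end{theorem}

\begin{proof}
Choose coordinates centered at $p$ in which $\pi=\pi_0+\ell+o(|z|)$, with $\ell$ linear. Choose $r_k\to0$ so slowly that $\sup|\pi_k-\pi|=o(r_k)$. Then, on $Q(1,1)$,
\[ \pi_k(r_kz)=\pi_0+r_k\ell(z)+o(r_k). \]
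Theorem \ref{thm:linearized} gives $\Jac_\pi(p)=J_\ell=0$.
\end{proof}

\subsection{Stability}

For Theorem \ref{thm:main:two} we need to know the kernel of $\ell\mapsto J_\ell$.

\begin{lemma}
\label{lem:kernel}
If $J_\ell=0$, then $\ell=\Lie_Z\pi_0+\mu$, where $Z$ is a vector field with quadratic coefficients and $\mu$ is a linear bivector field on $\R^d$.
\end{lemma}

\begin{proof}
Up to a constant factor, $J_\ell=[\pi_0,\ell]$. Use $\pi_0$ to identify multivector fields on $\R^n$ with differential forms on $\R^{2m}$ with values in multivector fields on $\R^d$. Then $[\pi_0,\cdot]$ becomes, up to sign, the de Rham differential in $x$. So the components of $\ell$ of form degree $0$, $1$ and $2$ are closed. The first one is independent of $x$, and the other two have quadratic primitives by the Poincar\'e lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main:two}]
Suppose that no such constant exists. Then there are bivector fields $\sigma_k$ satisfying the hypotheses and Poisson structures $\sigma'_k$ such that
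\[ j_k:=|\Jac_{\sigma_k}(0)|>0,\qquad \delta_k:=\|\sigma_k-\sigma'_k\|_{C^0}=o(j_k^2). \]
The sequence $j_k$ is bounded, so $\delta_k\to 0$. Also $\delta_k>0$. After passing to a subsequence and making linear changes of coordinates, which are bounded together with their inverses, we may assume that $\sigma_k(0)=\pi_0$, with $d\le3$.

Fix a complement to the kernel of $\ell\mapsto J_\ell$. By Lemma \ref{lem:kernel}, the linear part of $\sigma_k$ can be written as $\Lie_{Z_k}\pi_0+\mu_k+\ell_k$, where $Z_k$ and $\mu_k$ are bounded and $\ell_k$ lies in this complement. The norm of $\ell_k$ is comparable to $j_k$, so we may assume that $\ell_k/j_k\to\ell$, with $J_\ell\ne0$. Pulling back by $z\mapsto z-Z_k(z)$ removes the term $\Lie_{Z_k}\pi_0$. On a fixed ball around the origin, this preserves all our bounds up to constant factors. Thus we may assume that
\[ \sigma'_k=\pi_0+\mu_k(y)+\ell_k(z)+O(|z|^2)+O(\delta_k). \]
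Now set
\[ r_k:=\delta_k^{1/2},\qquad \eps_k:=r_kj_k,\qquad R_k:=r_k^{1/2}j_k. \]
Then $R_k\to0$ and $\eps_k/R_k\to0$, while $r_k^2=\delta_k$ and $r_kR_k$ are both $o(\eps_k)$. Therefore the Poisson structures $\pi_k(z):=\sigma'_k(r_kz)$ satisfy \eqref{eq:hypothesis} on $Q(1,R_k)$. Their rank is at most $2m+2$, because $d\le3$. This contradicts Theorem \ref{thm:linearized}.
\end{proof}

\begin{example}
\label{ex:exponent}
Let $m\ge1$ and $n\ge3$. Choose a compactly supported bivector field $\beta$ which near the origin equals a linear one $\ell$ with $J_\ell\neq0$. The bivector fields
\[ \pi_\delta(z):=\pi_0+\delta\,\beta(\delta^{-1/2}z) \]
are bounded in $C^2$ and lie within $O(\delta)$ of $\pi_0$. Their Jacobiator at the origin is $\delta^{1/2}J_\ell$. So the exponent in Theorem \ref{thm:main:two} is optimal.
\end{example}

\section{Splittings and isotopies of small energy}
\label{sec:flows}

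In this section $\pi_k$ is a sequence as in Theorem \ref{thm:linearized}, but the assumption on the rank is not used. We always take $k$ large. The Hamiltonian vector field $X_f=\{f,\cdot\}$ and its flow $\phi_f^t$ refer to $\pi_k$. Although we have no control on the derivatives of these flows, we do control their trajectories, and this suffices for the two constructions below.

\subsection{A uniform splitting theorem}

We first observe that the proof of Weinstein's splitting theorem \cite{We83} yields charts of uniform size.

\begin{lemma}
\label{lem:splitting}
There are Poisson structures $\nu_k=O(\eps_k)$ on $\{|y|<R_k/4\}\subset\R^d$ and open embeddings $\Phi_k:Q(\frac14,\frac{R_k}4)\to Q(\frac12,\frac{R_k}2)$ such that $\Phi_k^*\pi_k=\pi_0+\nu_k$ and
\begin{equation}\label{eq:chart}
|\Phi_k(x,y)-(x,y)|\le C\eps_k|x|,
\end{equation}
with $C$ independent of $k$.
\end{lemma}

\begin{proof}
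We split off one plane at a time. Write $z=(x_1,x_2,w)$ and $\pi_0=\partial_{x_1}\wedge\partial_{x_2}+\pi_0'$. Consider the vector fields
\[ X_{x_1}=\partial_{x_2}+O(\eps_k),\qquad Z:=-\frac{X_{x_2}}{\{x_1,x_2\}}=\partial_{x_1}+O(\eps_k). \]
They satisfy $X_{x_1}(x_1)=0$, $Z(x_1)=1$ and $Z(x_2)=0$. Denote the flow of $Z$ by $\zeta^s$, and define
\[ \Phi(s,t,w):=\phi^t_{x_1}\big(\zeta^s(0,0,w)\big). \]
This map is defined on the original domain shrunk by $O(\eps_k)$, and it differs from the identity by $O(\eps_k(|s|+|t|))$. We have $x_1\circ\Phi=s$, and $x_2$ increases strictly along the trajectories of $X_{x_1}$, with positive derivative. It follows that $\Phi$ is an injective local diffeomorphism.

Use $(s,t,w)$ as coordinates on its image. Then $X_s=\partial_t$. So $\{s,t\}=1$ and $\{s,w_i\}=0$, and by the Jacobi identity all coefficients of $\pi_k$ are independent of $t$. Along $\{t=0\}$ the form $\d t$ is a multiple of $\d x_2$, so $X_t$ is a multiple of $Z=\partial_s$. Hence $\{t,w_i\}=0$ there, and therefore everywhere. This gives $X_t=-\partial_s$, so the coefficients are also independent of $s$. We conclude that
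\[ \Phi^*\pi_k=\partial_s\wedge\partial_t+\pi'_k(w). \]
Along $\{s=t=0\}$ the differential of $\Phi$ is the identity up to $O(\eps_k)$, so $\pi'_k=\pi_0'+O(\eps_k)$. We repeat the construction with $\pi'_k$, and so on. After $m$ steps the domain has shrunk by $O(\eps_k)=o(R_k)$, and the composition of the maps obtained is the required embedding.
\end{proof}

\subsection{The effect of a non-zero Jacobiator}

\begin{lemma}
\label{lem:isotopy}
If $J_\ell\ne0$, then there are a vector $v\neq0$ and smooth time-dependent functions $H^t_k=o(\eps_k)$ on $Q(\frac12,\frac{R_k}2)$, $t\in[0,1]$, whose Hamiltonian flows $\Psi^t_k$ are defined on $Q(\frac13,\frac{R_k}3)$ and satisfy
\begin{equation}\label{eq:translation}
\Psi_k^t(z)=z+t\eps_kv+o(\eps_k).
\end{equation}
\end{lemma}

\begin{proof}
Choose linear functions $f$ and $g$, with $|\d f|,|\d g|\le\frac1{20}$, such that the vector $v:=J_\ell(f,g,\cdot)$ is non-zero. The flows below move $x$ by at most $\frac1{20}+O(\eps_k)$ and $y$ by $O(\eps_k)$, so they stay in $Q(1,R_k)$.

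For a linear function $h$ write $a_h:=\pi_0(\d h,\cdot)$ and $\ell_h:=\ell(\d h,\cdot)$. The first is a constant vector field and the second is a linear one. Let $q:=\ell(\d f,\d g)$, which is a linear function. By \eqref{eq:hypothesis},
\[ F_k:=g\circ\phi^1_f=g+\int_0^1\{f,g\}\circ\phi_f^s\,\d s=G_k+o(\eps_k), \]
where $G_k$ is the affine function
\[ G_k:=g+\eps_kq+\{f,g\}_0+\tfrac12\eps_k\,q(a_f). \]
Hamiltonian flows preserve $\pi_k$. Therefore the flow of $F_k$ is $\phi_f^{-1}\circ\phi_g^t\circ\phi^1_f$, and the isotopy
\begin{equation}\label{eq:four:flows}
\Psi_k^t:=\phi_{G_k}^{-t}\circ\phi^t_{F_k}=\phi_{G_k}^{-t}\circ\phi_f^{-1}\circ\phi_g^t\circ\phi^1_f
\end{equation}
is generated by $H_k^t:=(F_k-G_k)\circ\phi^t_{G_k}=o(\eps_k)$.

It remains to prove \eqref{eq:translation}. The four flows on the right in \eqref{eq:four:flows} are generated by affine functions with bounded differentials. Their vector fields differ by $o(\eps_k)$ from the affine vector fields
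\[ A_f:=a_f+\eps_k\ell_f,\qquad A_g:=a_g+\eps_k\ell_g,\qquad A_G:=A_g+\eps_ka_q. \]
The latter are uniformly Lipschitz. By Gronwall's lemma, replacing the four flows by the corresponding affine ones changes $\Psi^t_k$ by $o(\eps_k)$. The pullback of $A_g$ by the time-one flow of $A_f$ is
\[ A_g+\eps_k\big(\ell_g(a_f)-\ell_f(a_g)\big)+O(\eps_k^2). \]
Hence the composition of the affine flows is generated by a vector field of the form
\[ \eps_k\big(\ell_g(a_f)-\ell_f(a_g)-a_q\big)+O(\eps_k^2). \]
By \eqref{eq:J}, the vector in parentheses is $v$.
\end{proof}

\section{Two-dimensional leaves}
\label{sec:leaves}

A leaf of a small Poisson structure can be long and still have tiny area: think of a thin cylinder, or of the boundary of a thickened tree. The aim of this section is to show that such a leaf acquires large area when it is cut at two places and unwrapped. Lengths and distances are Euclidean, areas are symplectic, and $\|\nu\|$ denotes the supremum of the operator norm.

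\begin{proposition}
\label{prop:leaves}
Let $\nu$ be a Poisson structure on a neighborhood of $\{|y|\le r\}\subset\R^d$. Assume that the leaf through the origin is two-dimensional and meets the sphere $\{|y|=r\}$. Let $V:=\{0<|y|<r\}$ and $0<b<r/4$. Then there exist
\begin{enumerate}[(i)]
\item a point $p$ with $|p|=r/2$,
\item a symplectic leaf $\Sigma$ of $\nu|_V$,
\item a connected open subset $W$ of the universal cover $\widetilde\Sigma$,
\end{enumerate}
such that $W$ lies over the ball $\{|y-p|<2b\}$ and has area at least $b^2/(9\|\nu\|)$.
\end{proposition}

\begin{proof}
Consider the piecewise smooth paths in the given leaf which join the origin to the sphere $\{|y|=r\}$. Choose one, $\beta$, whose length is within $b/4$ of the infimum. Passing to a subpath, we may assume that $\beta$ lies in $V$ except for its endpoints. Let $\Sigma$ be the leaf of $\nu|_V$ which contains its interior.

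Let $p$ be a point of $\beta$ with $|p|=r/2$. Let $\alpha$ be the subpath which starts at $p$ and stops at the first point $p'$ at distance $b$ from $p$. Choose an affine function $h$ with
\[ |\d h|=1,\qquad h(p)=0,\qquad h(p')=b, \]
and put $T:=b/(3\|\nu\|)$. In time $T$, a trajectory of $X_h$ has length at most $b/3$. So if it starts on $\alpha$, it stays in $\{|y-p|<2b\}\subset V$. We call an orbit of $X_h$ \emph{short} if it is periodic, with minimal period at most $T$, and contractible in $\Sigma$.

Let $c\in(\frac b3,\frac{2b}3)$ be a regular value of $h\circ\alpha$ which is not attained at a corner. Then $\alpha$ crosses $\{h=c\}$ transversely, an odd number of times, and $X_h\neq0$ at the crossings. We claim that:
\begin{itemize}
\item at least one of these crossings does not lie on a short orbit.
\end{itemize}
Otherwise, some short orbit $\gamma\subset\{h=c\}$ is crossed by $\alpha$ an odd number of times. Being an embedded contractible circle, $\gamma$ bounds a compact disc $\Delta\subset\Sigma$. By parity, one of the points $p$, $p'$ lies in $\Delta$, and its distance to $\gamma$ is at least $b/3$. On the other hand, $\Delta$ is compact in $V$, so near its two ends $\beta$ lies outside $\Delta$. It follows that $\beta$ has a subpath of length at least $2b/3$ with both endpoints on $\gamma$. Replacing it by an arc of $\gamma$ shortens $\beta$ by at least $b/3$. This contradicts the choice of $\beta$ and proves the claim.

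Now lift $\alpha$ to $\widetilde\Sigma$. Let $W$ be the connected component of the preimage of $\{|y-p|<2b\}$ which contains this lift. The surface $\Sigma$ is orientable, so $\pi_1(\Sigma)$ is torsion free. Hence a non-constant trajectory which is not short lifts to one which is injective on $[0,T]$. By the claim and Sard's theorem, for almost every $c\in(\frac b3,\frac{2b}3)$ the set $W\cap\{h=c\}$ contains an injective trajectory of duration $T$. Where $X_h\ne0$, the area element is $|\d h\wedge\d\tau|$, with $\tau$ the time along the flow. The coarea formula shows that the area of $W$ is at least $Tb/3$.
\end{proof}

\section{Proof of the rigidity theorem}
\label{sec:proof}

We now prove Theorem \ref{thm:linearized}. We use the following result, in which it is essential that nothing is assumed about the manifold at infinity. The \emph{capacity} of a standard ball is the area of its equatorial disc.

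\begin{theorem}[Energy-capacity inequality {\cite[Theorem 1.1]{LM95}}]
\label{thm:LM}
Let $P$ be a symplectic manifold and let $K\subset P$ be a symplectically embedded closed ball of the same dimension and of capacity $c$. If the flow of a compactly supported Hamiltonian $H^t$ takes $K$, at time $t_0$, to a set disjoint from $K$, then
\[ \int_0^{t_0}(\max H^t-\min H^t)\,\d t\ge c/2 . \]
\end{theorem}

If $m=0$ then $J_\ell=0$ by \eqref{eq:J}, so let $m\ge1$. Take $\Phi_k$ and $\nu_k$ as in Lemma \ref{lem:splitting}, and write $D:=(-\frac14,\frac14)^{2m}$. By assumption, $\nu_k$ has rank at most $2$. Let $L_k$ be its leaf through the origin, and let
\[ \rho_k:=\sup\{|y|:y\in L_k\}. \]
After passing to a subsequence, one of the following holds:
\begin{enumerate}[(a)]
\item $\rho_k=o(\eps_k)$, and each $L_k$ is a point or has finite area;
\item $\rho_k=o(\eps_k)$, and each $L_k$ has infinite area;
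\item $\rho_k>c_0\eps_k$, for some constant $c_0>0$.
\end{enumerate}

\subsection{Leaves of finite area}

Assume (a). Let $\mu_k$ be the probability measure on $L_k$ proportional to the area, or the point mass if $L_k$ is a point. We integrate over the leaf $D\times L_k$ with respect to $\d x\otimes\mu_k$, and we regard functions on $Q(1,R_k)$ as functions on this leaf by means of $\Phi_k$.

Let $F$ be a smooth function on the domain of $\Phi_k$ which vanishes for $x$ outside a compact subset of $D$. The closure of $L_k$ is compact, so the flow of $X_F$ on $D\times L_k$ is complete. It preserves our finite measure. Differentiating at $t=0$, we obtain
\begin{equation}\label{eq:invariance}
\int\{F,G\}=0,\qquad\text{for all smooth } G.
\end{equation}
Let $\chi=\chi(x)$ be a bump function with integral $1$ supported in $(-\frac18,\frac18)^{2m}$. By \eqref{eq:chart}, we can take for $F$ any multiple of $\chi\circ\Phi_k$. So for linear functions $f,g,h$, the Jacobi identity for $\pi_k$ and \eqref{eq:invariance} give
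\[ 0=\sum_{\mathrm{cyc}}\int\chi\{f,\{g,h\}\}=\sum_{\mathrm{cyc}}\int\{\chi,f\}\{g,h\}=\sum_{\mathrm{cyc}}\int\{\chi,f\}\big(\{g,h\}-\{g,h\}_0\big). \]
In the last step we used that $\{g,h\}_0$ is constant. Divide by $\eps_k$ and let $k\to\infty$. On $D\times L_k$ we have $\Phi_k(x,y)=(x,0)+o(1)$, so \eqref{eq:hypothesis} and an integration by parts yield
\[ 0=\sum_{\mathrm{cyc}}\int_D\{\chi,f\}_0\;\ell(\d g,\d h)(x,0)\,\d x=J_\ell(f,g,h). \]
This proves the theorem in case (a).

\subsection{Displacing a ball}

Assume (b) or (c), and suppose that $J_\ell\ne0$. Take $v$ and $H^t_k$ from Lemma \ref{lem:isotopy}. In case (b), put $c_0:=1$. Fix $t_0\in(0,1]$ and then $a\in(0,\frac1{10})$ such that
\begin{equation}\label{eq:constants}
(3C+7)\,a<t_0|v|\le c_0/4,
\end{equation}
where $C$ is the constant in \eqref{eq:chart}.

\smallskip
\emph{Step 1: the covering.} We claim that there are an open set $V_k\subset\R^d$, a point $p_k$, a covering $\widetilde\Sigma_k$ of a leaf of $\nu_k|_{V_k}$ and a connected open set $W_k\subset\widetilde\Sigma_k$, such that:
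\begin{itemize}
\item $V_k$ contains the ball $\{|y-p_k|<c_0\eps_k/2\}$;
\item $W_k$ lies over the ball $\{|y-p_k|<2a\eps_k\}$;
\item the area of $W_k$ is at least $c_1\eps_k$, with $c_1>0$ independent of $k$.
\end{itemize}
In case (b), let $V_k$ be the domain of $\nu_k$, $p_k=0$ and $W_k=\widetilde\Sigma_k=L_k$. In case (c), apply Proposition \ref{prop:leaves} with $r=c_0\eps_k$ and $b=a\eps_k$, and recall that $\|\nu_k\|=O(\eps_k)$.

\smallskip
\emph{Step 2: the ball.} Let $h(z):=\langle z,v\rangle/|v|$. In the symplectic manifold $P_k:=D\times\widetilde\Sigma_k$, consider the open set
\[ U_k:=\{x:\ |x|<a,\ |h(x,0)|<a\eps_k\}\times W_k. \]
After a unitary change of the coordinates $x$, the function $h(x,0)$ is a multiple of $x_1$. So the first factor contains a product of $m$ rectangles, each with area bounded below by a constant times $\eps_k$. By Moser's theorem, a connected surface contains a symplectically embedded disc of any area smaller than its own. We conclude that $U_k$ contains a closed symplectic ball $K_k$ of capacity $c_2\eps_k$, with $c_2>0$ independent of $k$. Notice that $h$ varies by at most $6a\eps_k$ on the image of $U_k$ in $D\times V_k$.

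\smallskip
\emph{Step 3: the displacement.} Let $z(t)=(x(t),y(t))$ be a trajectory of $H^t_k\circ\Phi_k$, with respect to $\pi_0+\nu_k$, which starts in the image of $U_k$. Then $\Phi_k(z(t))=\Psi_k^t(\Phi_k(z(0)))$. As long as $|x(t)|\le2a$, the estimates \eqref{eq:chart} and \eqref{eq:translation} give
\[ |z(t)-z(0)-t\eps_kv|\le3Ca\eps_k+o(\eps_k). \]
By \eqref{eq:constants}, for $k$ large and $t\le t_0$, the trajectory therefore remains in a compact subset of $\{|x|<2a\}\times V_k$. In particular it exists up to time $t_0$ and stays in one leaf of $D\times V_k$, so it lifts to $P_k$. The same estimate shows that
\[ h(z(t_0))-h(z(0))>6a\eps_k. \]
Hence the flow of the lifted Hamiltonian takes $K_k$, at time $t_0$, to a set disjoint from $K_k$.

Finally, multiply the lifted Hamiltonian by a compactly supported function on $P_k$, with values in $[0,1]$, which equals $1$ near the compact set swept out by $K_k$. The result still displaces $K_k$, and it is $o(\eps_k)$. Theorem \ref{thm:LM} gives $c_2\eps_k=o(\eps_k)$. This contradiction completes the proof of Theorem \ref{thm:linearized}.\qed

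\section{An example in corank four}
\label{sec:example}

In this section we prove the following result. Theorem \ref{thm:main:three} follows from it by taking the product with a standard symplectic cube of dimension $2m-2$, and with a cube of dimension $c-4$ carrying the zero Poisson structure.

\begin{proposition}
\label{prop:example}
On the cube $(-1,1)^6$, the bivector field
\[ \pi=\partial_{x_1}\wedge(\partial_{x_2}+x_1\partial_{x_3}),\qquad\text{for which}\quad \Jac_\pi(\d x_1,\d x_2,\d x_3)=1, \]
is a uniform limit of non-degenerate Poisson structures.
\end{proposition}

\subsection{A contact fiber bundle}

Let $N$ be the quotient of $\R^3$, with coordinates $(u,v,\theta)$, by the group generated by the unit translations in $v$ and in $\theta$ and by the map $(u,v,\theta)\mapsto(u+1,v,\theta+v)$. This is a circle bundle over $\T^2$, with connection form
\[ \vartheta:=\d\theta-u\,\d v. \]
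Let $X:=N\times\T^2$, with coordinates $(a,b)$ on the second factor. We view $X$ as a bundle of 3-tori over the $(u,v)$-torus.

\begin{lemma}
\label{lem:contact}
There are a 1-form $\lambda$ on $X$, which restricts to a contact form on each fiber, and a function $w\in C^\infty(N)$, such that $Y:=\theta+w$ satisfies $\partial_\theta Y\ge0$ and is constant along the fiberwise Reeb flow.
\end{lemma}

We need the following form of Eliashberg's theorem.

\begin{theorem}[\cite{El89}; see also {\cite[Theorem 1.2]{BEM15}}]
\label{thm:Eliashberg}
Let $S$ be an oriented 3-manifold, $A\subset S$ a closed subset with connected complement, and $\Delta\subset S\setminus A$ a disc. Fix a germ of cooriented positive contact structure along $A\cup\Delta$ for which $\Delta$ is overtwisted. Then the inclusion of the space of positive contact structures extending this germ into the space of cooriented plane fields extending it is a weak homotopy equivalence.
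\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:contact}]
On $[0,5]\times\T^2$, with coordinates $(t,a,b)$, let $\xi_0$ be obtained from $\ker(\d a+t\,\d b)$ by a full Lutz twist inside $\{3<t<4\}$. This region then contains an overtwisted disc $\Delta$. As a cooriented plane field, $\xi_0$ is homotopic to $\ker\d t$. We call $[1,2]\times\T^2$ the \emph{standard slab}.

Take a fine regular triangulation of the base torus. For each vertex $j$, let $B_j$ be a small closed disc whose interior contains the closed star of $j$. Through any point over $j$ there is a section of $N|_{B_j}$ whose image has small diameter, and each $B_j$ meets a bounded number of the other discs. So we can choose such sections, one after the other, with pairwise disjoint images. Thickening them, we obtain disjoint fiber-preserving embeddings $B_j\times[0,5]\to N$, with $t$ increasing with $\theta$. These give disjoint boxes $B_j\times[0,5]\times\T^2\subset X$. Using the homotopy from $\xi_0$ to $\ker\d t$, we find a fiberwise plane field on $X$ which equals $\ker\d\theta$ outside the boxes and has the following property:
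\begin{itemize}
\item[$(*)$] over the closed star of each $j$, it equals $\xi_0$ near the standard slab and near the disc $\Delta$ of the $j$-th box.
\end{itemize}

We deform it to a family of contact structures satisfying $(*)$, by induction over the skeleta of the base. For a simplex $\sigma$, let $I(\sigma)$ be the non-empty set of vertices whose closed star contains $\sigma$. Trivialize $X|_\sigma$ compatibly with the boxes indexed by $I(\sigma)$. In a fiber, each component of the complement of their standard slabs lies directly above one of these slabs, so it contains the corresponding overtwisted disc. By Theorem \ref{thm:Eliashberg}, applied to each component, the family over $\sigma$ can be deformed to a family of contact structures, relative to $\partial\sigma$ and to these slabs and discs. If $\sigma$ is a face of $\sigma'$ then $I(\sigma')\subset I(\sigma)$. So the deformation extends over the higher simplices while preserving $(*)$.

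Let $\{c_j\}$ be a partition of unity subordinate to the open stars. Choose fiberwise contact forms for the resulting family which equal $\d a+t\,\d b$ near the disjoint compact sets $\operatorname{supp}c_j\times[\frac43,\frac53]\times\T^2$. The contact condition is open, so we may take them to depend smoothly on the base point. Let $\lambda$ be any extension to a 1-form on $X$.

Finally, let $\varphi\ge0$ be a function supported in $[\frac43,\frac53]$ with integral $1$. The fiberwise 1-form on $N$ which equals $c_j\varphi(t)\,\d t$ on the $j$-th box, and vanishes elsewhere, has integral $1$ on each circle. So it is the fiberwise differential of $\theta+w$, for some $w\in C^\infty(N)$. On its support the Reeb vector field is $\partial_a$, which it annihilates.
\end{proof}

\subsection{The approximating symplectic structures}

\begin{proof}[Proof of Proposition \ref{prop:example}]
On $X\times\R$, with $s$ the last coordinate, consider the closed 2-form $\Omega_0:=\d(e^s\lambda)$. Its restriction to each fiber over the $(u,v)$-torus is symplectic. Write the corresponding vertical bivector field as $e^{-s}\Lambda$. Let $e_u$ and $e_v$ be the lifts of $\partial_u$ and $\partial_v$ which are $\Omega_0$-orthogonal to the fibers, and write $\Omega_0(e_u,e_v)=e^sf$.

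The objects $\Lambda$, $e_u$, $e_v$ and $f$ are invariant under translations in $s$. Since $X$ is compact, $f$ is bounded, and so are the values of $\Lambda$, $e_u$ and $e_v$ on the forms $\vartheta$, $\d a$, $\d b$, $\d s$, $\d w$. Moreover, $\Lambda(\d s,\cdot)$ is, up to sign, the fiberwise Reeb vector field. Hence
\begin{equation}\label{eq:Reeb}
\Lambda(\d s,\d Y)=0.
\end{equation}

We now pass to the universal cover $\R^6$. For small $\rho>0$, put
\[ \kappa:=\rho^3e^{-1/\rho^2},\qquad \eta:=\rho\,\kappa\, e^{-1/\rho^2}. \]
On $\{|s|<\rho^{-2}\}$ we have $\kappa e^s\le\rho^3$. So there the closed form $\rho^2\d u\wedge\d v+\kappa\,\Omega_0$ is symplectic, with Poisson structure
\begin{equation}\label{eq:coupling}
\pi_\rho=\frac{e_u\wedge e_v}{\rho^2+\kappa e^sf}+\frac{\Lambda}{\kappa e^s}.
\end{equation}
Consider the functions
\[ x_1=\rho u,\quad x_2=\rho v,\quad x_3=\rho^2\big((1-\eta)Y+\eta\theta\big),\quad x_4=\eta a,\quad x_5=\eta b,\quad x_6=\rho^2s. \]
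They are global coordinates on $\R^6$, because $\partial_\theta x_3>0$ and $x_3-\rho^2\theta$ is bounded. In these coordinates, $\pi_\rho$ is defined on the cube $(-1,1)^6$.

Since $\d x_3=\rho^2(u\,\d v+\vartheta+(1-\eta)\d w)$, we find that, as $\rho\to0$,
\[ \rho^{-1}e_u=\partial_{x_1}+O(\rho),\qquad \rho^{-1}e_v=\partial_{x_2}+x_1\partial_{x_3}+O(\rho). \]
So the first term in \eqref{eq:coupling} is $\pi+O(\rho)$ on the cube. As for the second, $\Lambda$ annihilates $\d x_1$ and $\d x_2$. By \eqref{eq:Reeb}, all the remaining coefficients $\Lambda(\d x_i,\d x_j)$ are $O(\eta)$. Since $\eta/(\kappa e^s)\le\rho$, the second term is $O(\rho)$. Therefore $\pi_\rho\to\pi$ uniformly.
\end{proof}

\begin{remark}
The only step in the proof of Theorem \ref{thm:linearized} which uses the bound on the rank in an essential way is the construction of large balls in the transverse leaves. In the example these leaves are pieces of the symplectization of an overtwisted contact structure, rescaled by the tiny factor $\kappa$.
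\end{remark}

\appendix

\section{Uniform limits in Dirac geometry}

Locally, Dirac structures can be turned into Poisson structures without changing the dimension of $L\cap T^*M$. This reduces Corollary \ref{cor:Dirac} to Theorem \ref{thm:main:one}.

\begin{proof}[Proof of Corollary \ref{cor:Dirac}]
Let $L_k\to L$ be Dirac structures and let $p\in M$. The Lagrangian subspace $L_p$ is determined by its projection $E\subset T_pM$ together with a 2-form $\omega_E$ on $E$, and $L_p\cap T_p^*M$ is the annihilator of $E$.

If $\dim E$ is odd, we take the product of $L$ and of all the $L_k$ with the Dirac structure $T\R$ on $\R$. This changes neither involutivity nor the codimension of $E$. So we may assume that $\dim E$ is even. Choose a closed 2-form $\omega$ near $p$ such that $\omega_E+\omega|_E$ is non-degenerate. On a fixed neighborhood of $p$, the gauge transform $e^\omega L$ is the graph of a smooth bivector field $\pi$, which has corank at most $3$. For $k$ large, $e^\omega L_k$ is the graph of a Poisson structure $\pi_k$, and $\pi_k\to\pi$. By Theorem \ref{thm:main:one}, $\pi$ is Poisson. Hence $L$ is involutive near $p$.
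\end{proof}

\end{document}
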